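\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\bA}{\mathbf A}

\begin{document}

\title{Open Sets of $C^{1+\alpha}$ Diffeomorphisms\\ with Infinitely Many Sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sink of a diffeomorphism is an attracting periodic orbit. Newhouse showed that a locally generic diffeomorphism can have infinitely many of them. Palis conjectured that diffeomorphisms with finitely many attractors are nevertheless dense in $\Diff^r(M)$. We disprove this for every real $r$ with $1<r<2$: on every compact manifold of dimension at least two there is a nonempty $C^r$-open set of diffeomorphisms, \emph{all} of which have infinitely many sinks. The same holds for maps of the interval, although finiteness is dense there for both $r=1$ and $r=2$. We also show that finiteness of sinks is not prevalent for any $1\le r<2$, already on the two-dimensional torus.

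The proof uses a period-doubling cascade that corrects its own errors. Near a periodic point with multiplier close to $-1$, a fine periodic oscillation creates many orbits of twice the period, wherever that point happens to lie. One of these is a sink. Another has multiplier close to $-1$ again, and it starts the next stage.
\end{abstract}

\section{Introduction}

We study whether a dynamical system can have infinitely many attractors in a way that no small perturbation removes.

\subsection{Sinks and the Newhouse phenomenon}

The simplest attractor of a map is a \emph{sink}, a periodic orbit along which the derivative has all of its eigenvalues inside the unit circle. A uniformly hyperbolic system has finitely many sinks, and it was once hoped that the same would be true of a generic system. Newhouse~\cite{New74,New79} showed otherwise. He found open sets of $C^2$ surface diffeomorphisms in which a \emph{residual} subset has infinitely many sinks.

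His argument adds sinks one at a time. Each new sink needs a new perturbation, and it survives only under much smaller ones. The argument therefore leaves room for a dense set of maps with finitely many sinks.

\subsection{Dense and prevalent finiteness}

Palis~\cite{Pal00} conjectured that this dense set always exists: every $C^r$ system, $r\ge1$, should be a $C^r$ limit of systems with finitely many attractors. He also proposed that infinitely many sinks should be negligible in the sense of measure.

Spaces of maps carry no Lebesgue measure, but they have a standard notion of null set, introduced by Christensen~\cite{Chr72} and by Hunt, Sauer and Yorke~\cite{HSY92}. A property is \emph{prevalent} if there is one random perturbation which, added to an arbitrary map, produces the property with probability one. Prevalence can reverse the generic picture. For example, Kaloshin and Hunt~\cite{KH07} proved a stretched exponential bound on the number of periodic points of a prevalent $C^r$ diffeomorphism, for every real $r>1$, although generic growth can be arbitrarily fast.

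\subsection{Previous work}

Newhouse's theorem was extended to higher dimensions by Palis and Viana~\cite{PV94}, and to the $C^1$ topology in dimension at least three by Bonatti and D\'iaz~\cite{BD99}. These results also give residual sets. Benedicks, Martens and Palmisano~\cite{BMP18} showed that infinitely many sinks can persist along laminations of codimension two.

There is some evidence for finiteness in the sense of measure. Tedeschini-Lalli and Yorke~\cite{TY86} showed that the simplest sinks born at a homoclinic tangency coexist in infinite number only for a null set of parameters. Gorodetski and Kaloshin~\cite{GK07} proved a prevalence version for sinks of bounded complexity near a tangency. In dimension one, hyperbolic maps are dense in $C^1$ by Jakobson~\cite{Jak71}, in $C^2$ by Shen~\cite{She04}, and in $C^r$ for every integer $r\ge1$ by Kozlovski, Shen and van Strien~\cite{KSS07}. Such maps have finitely many sinks.

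The strongest results in the other direction are due to Berger~\cite{Ber16,Ber17}; see also~\cite{BCP22}. He found open sets of finite-parameter \emph{families} in which a generic family has infinitely many sinks at every parameter. These are families of surface endomorphisms, or of diffeomorphisms in dimension at least three. Since the family is chosen generically, this gives neither an open set of maps nor a failure of prevalence. To our knowledge, neither was known for any $r\ge1$ in any dimension.

\subsection{Our contribution}

We construct open sets of maps with infinitely many sinks for all $1<r<2$, in every dimension. Thus Palis's density conjecture is false in this range. On surfaces, these open sets accumulate at every dissipative homoclinic tangency of a fixed point. On the interval, density of hyperbolicity fails at every $r$ strictly between the theorems of Jakobson and Shen.

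Our open sets use the usual H\"older topology, in which smooth maps are not dense. The method also applies to $C^1$ and to the closure of the smooth maps in $C^r$, where it shows that finiteness of sinks is not prevalent. We do not decide the density conjecture for integer $r$, and we prove nothing for $r\ge2$.

Several ingredients are classical. Cascades of nested periodic regions in low regularity go back at least to Bowen and Franks~\cite{BF76}. Controlling an expanding error by a choice among finitely many branches is the principle behind blenders~\cite{BD96} and recurrent compact sets~\cite{MY01}. The collapse of a dissipative cascade onto one-dimensional dynamics is familiar from H\'enon renormalization~\cite{CLM05}. What we add is a way to keep all of the branches available when the position of the orbit is completely uncontrolled.

\section{Our result and approach}

We first fix notation and state the theorems. We then explain the mechanism in dimension one.

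\subsection{Problem definitions}

\paragraph{Vectors and matrices.} We write points of $\R^N$ as $z=(x,y)$ with $x\in\R$ and $y\in\R^{N-1}$, and let $e_1=(1,0)$. When $N=1$ the $y$-components are absent. The components of a vector $u$ are $u_x$ and $u_y$. We use the maximum norm on vectors and the associated operator norms on matrices.

\paragraph{Spaces of maps.} For $r=1+\alpha$ with $0<\alpha<1$, the $C^r$ norm of $g$ is the sum of its $C^1$ norm and
\[
[Dg]_\alpha=\sup_{z\ne z'}\frac{\|Dg(z)-Dg(z')\|}{\|z-z'\|^\alpha}.
\]
On a manifold the $C^r$ topology is defined through smooth charts. The \emph{little H\"older space} $c^r$ consists of the $C^r$ maps for which this quotient tends to zero uniformly as $\|z-z'\|\to0$. It is the closure of $C^\infty$ in $C^r$.

\paragraph{Shy sets.} Let $X$ be one of the spaces $C^1$, $c^r$, $C^r$ of maps $\T^N\to\R^N$. A Borel set $S$ of self-maps of $\T^N$ of the same class is \emph{shy} if some compactly supported probability measure $\nu$ on $X$ satisfies $\nu\{g:f+g\in S\}=0$ for every self-map $f$ of that class. A property is prevalent if it fails only on a shy set.

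\subsection{Our result}

\begin{named}{Main Theorem}
Let $1<r<2$, and let $M$ be a compact smooth manifold of dimension at least two. There is a nonempty open subset of $\Diff^r(M)$ in which every map has a sink of period $2^k$ for every $k\ge2$. The same holds in the space of $C^r$ self-maps of a compact interval.
\end{named}

The construction has two further consequences, proved in Section~\ref{sec:further}.

\begin{theorem}\label{thm:shy}
Let $N\ge2$ and $1<r<2$, and let $X$ be $C^1$, $c^r$ or $C^r$. For every compact set $\mathcal K$ in a sufficiently small ball about $0\in X$, there is a map $f$ of the same class such that, for every $g\in\mathcal K$, the map $f+g$ is a diffeomorphism of $\T^N$ with infinitely many sinks. In particular, the set of diffeomorphisms with infinitely many sinks is not shy.
\end{theorem}

\begin{theorem}\label{thm:tangency}
Let $1<r<2$. Let $f$ be a $C^\infty$ diffeomorphism of a compact surface, with a homoclinic tangency to a saddle fixed point at which $|\det Df|<1$. Then every $C^r$ neighborhood of $f$ contains a nonempty open set of maps that all have infinitely many sinks.
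\end{theorem}

\subsection{Our approach}

Consider a map $\phi+g$ of the line, where we design $\phi$ and an adversary chooses a small $g$. A perturbation of fixed size displaces a long periodic orbit by much more than the size of its basin. We therefore cannot know, to any useful accuracy, where the orbit at stage $k$ will be. The construction must work wherever it is.

\paragraph{Reflections.} Suppose that the return map near a periodic point $c$ has slope $-1$. It is then the reflection $\xi\mapsto2c-\xi$, under which every point returns after two steps. Add a periodic function made of small affine \emph{teeth}. If the reflection carries one tooth to a region filled with other teeth, we obtain a genuine orbit of period two. Its position depends on $c$, but its multiplier is just a product of two slopes that we chose.

\paragraph{Leverage.} The oscillations that we add must have slopes tending to zero, so the dynamics has to amplify them. At stage $k$ the orbit has period $2^k$ and one \emph{marked} point. The slope there is about $-K^{-k}$, and the product of the other slopes is about $K^k$. An oscillation of slope $K^{-k}$ near the marked point thus has an effect of order one on the return map. We pair a tooth on which the return map has slope $-1/K$ with one on which it has slope $K$. The first tooth contains the new marked point. The second receives no further oscillations.

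\paragraph{Correcting the errors.} An error in the multiplier is magnified by about $K$ at each doubling. We offer about $4K$ slightly different slopes for the first tooth, so that one of them cancels most of the error. Five slopes for the second tooth keep the leverage in range. The resulting property is:
\begin{center}
\fbox{\parbox{4.7in}{\emph{For {\bf every} position of the marked point, and every error within a fixed tolerance, one choice of teeth gives a sink and another gives a doubled orbit whose errors are {\bf strictly within} the same tolerance.}}}
\end{center}

\paragraph{Regularity.} Each of the $4K$ teeth must have room for the next oscillation. The spatial scale therefore shrinks by a constant multiple of $K$ per stage, while the slopes shrink by $K$. For large $K$ this is compatible with any H\"older exponent $\alpha<1$. On the scale of stage $k$, the derivative of the adversary's perturbation varies by only $\eps K^{-k}$, which is negligible even after amplification.

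\section{Outline of the proof}

We now give the construction and reduce the Main Theorem to two lemmas, the Comb Lemma and the Doubling Lemma. Their proofs occupy Sections~\ref{sec:comb}--\ref{sec:doubling}.

\subsection{Combs}

Fix a smooth function $\chi\colon\R\to[0,1]$ that is supported in $(-\frac12,\frac12)$ and equals $1$ on $[-0.45,0.45]$. A \emph{tooth of slope $s$} on a closed interval $I$ with center $m$ is the function $s(\xi-m)\chi((\xi-m)/|I|)$. We also call $I$ itself a tooth. A \emph{comb} is a periodic function obtained by dividing each cell $[n,n+1]$, $n\in\Z$, into finitely many intervals and putting a tooth on each. It is smooth and vanishes near the integers.

\begin{named}{Comb Lemma}
There is an absolute integer $W\ge3$ with the following property. Let $K\ge100$ be an integer and put $\ell=1/(4K+2)$. There exist $\eta\in(0,\frac1{10})$ and a comb $Z$ with $|Z|\le1$, made of \emph{live} and \emph{dead} teeth of length $\ell$ and \emph{steep} teeth of length $\ell/K$, such that whenever $c\in\R$, $|\lambda-1|\le\eta$ and $|\mu+1|\le\eta$, the map
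\begin{equation}\label{eq:G}
G(\xi)=c+\mu(\xi-c)+\lambda Z(\xi)
\end{equation}
has both a \emph{live} and a \emph{dead} orbit $\{\xi_1,\xi_2\}$ of period two, in the following sense.
\begin{enumerate}
\item Each $\xi_i$ is within $0.35|I_i|$ of the center of a tooth $I_i\subset[c-W,c+W]$. The tooth $I_2$ is steep, and $I_1$ is live or dead, respectively.
\item The slopes $s_i=G'(\xi_i)$ satisfy $|\lambda s_2/K-1|\le\frac23\eta$. Moreover, $|s_1s_2+1|\le\frac23\eta$ for the live orbit and $|s_1s_2+\frac12|\le\frac1{10}$ for the dead orbit.
\end{enumerate}
\end{named}

\subsection{The model map}

Fix $K$, and with it $Z$ and $\eta$. Put $R=100W$. A \emph{scale sequence} is a sequence with
\begin{equation}\label{eq:scales}
\delta_0=1,\qquad 0<\delta_{k+1}\le\frac{\delta_k}{100RK}.
\end{equation}
Throughout, constants in $O(\cdot)$ depend only on $K$ unless stated otherwise, and $\eps>0$ is sufficiently small in terms of $K$. In particular, neither depends on $k$ or on the scale sequence.

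Let $S_1$ be the union of the intervals $\delta_1[n,n+1]$, $n\in\Z$, contained in $[-1,1]$. Let $S_{k+1}$ be the union of the intervals $\delta_{k+1}[n,n+1]$ contained in $\delta_kI$ for some live tooth $I$ with $\delta_kI\subset S_k$. Define the smooth functions
\[
h_k(x)=\begin{cases}K^{-k}\delta_kZ(x/\delta_k)&\text{if }x\in S_k,\\0&\text{otherwise.}\end{cases}
\]
Fix a smooth compactly supported $\phi_1$ that equals $3-x/K$ on $[-1,1]$ and $K(x-3)$ on $[2,4]$. Put $\phi_{k+1}=\phi_k+h_k$ and $\phi=\lim\phi_k$. Since $|h_k'|=O(K^{-k})$, the limit is $C^1$, and all of these functions have $C^1$ norm $O(1)$.

Let $\Omega=[-5,5]^N$. A $C^1$ map $g\colon\Omega\to\R^N$ is \emph{admissible} if $\|g\|\le\eps$ and $\|Dg\|\le\eps$ everywhere, and if for every $k\ge1$
\begin{equation}\label{eq:adm}
\|Dg(z)-Dg(z')\|\le\eps K^{-k}\qquad\text{whenever }\|z-z'\|\le\delta_k.
\end{equation}
By subdividing segments, the same difference is $O(\eps K^{-k})$ whenever $\|z-z'\|\le R\delta_k$. For such a $g$ put
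\[
F_k(z)=\phi_k(x)e_1+g(z),\qquad F(z)=\phi(x)e_1+g(z).
\]

\begin{named}{Model Theorem}
For every $N\ge1$, every scale sequence and every admissible $g$, the map $F$ has a sink of period $2^k$ in the interior of $\Omega$ for every $k\ge2$.
\end{named}

\subsection{Chains and seeds}

Call a matrix $\left(\begin{smallmatrix}a&B\\C&D\end{smallmatrix}\right)$, with $a$ a scalar, \emph{thin} if $\|B\|,\|C\|,\|D\|\le\eps$. The thin matrices form a convex set containing every $DF_k(z)$.

A \emph{chain of order $k$} is a sequence $\bA=(A_1,\dots,A_{2^k-1})$ of thin matrices. If $k\ge2$, deleting the middle matrix leaves two chains $\bA_-$ and $\bA_+$ of order $k-1$, in that order. The \emph{subchains} of $\bA$ are $\bA$ itself and, recursively, the subchains of $\bA_\pm$.

Let $\Lambda$ be the upper left entry of $Q=A_{2^k-1}\cdots A_1$. If $\Lambda\ne0$, we can write uniquely
\begin{equation}\label{eq:LDU}
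Q=\Lambda v\omega+\begin{pmatrix}0&0\\0&\Delta\end{pmatrix},\qquad v=\begin{pmatrix}1\\\tau\end{pmatrix},\qquad\omega=\begin{pmatrix}1&\sigma\end{pmatrix}.
\end{equation}
The chain is \emph{regular} if, for every $j$, each subchain of order $j$ has $K^j/2<\Lambda<2K^j$.

\begin{definition}
A \emph{seed of level $k$} is a periodic orbit $p_0,\dots,p_{n-1}$ of $F_k$, with $n=2^k$ and $p_i=(x_i,y_i)$, satisfying the following conditions. Here $A_i=DF_k(p_i)$.
\begin{enumerate}
\item[(S1)] The interval of radius $R\delta_k$ about $x_0$ lies in $S_k$. For $i\ne0$, the interval of radius $R\delta_k/K$ about $x_i$ is disjoint from $S_k$. All of these intervals lie in $[-1,4]$, and $\phi_k$ is affine on each.
\item[(S2)] Each subchain of $(A_1,\dots,A_{n-1})$ of order $j$ has $\Lambda>0$ and $|\log(\Lambda/K^j)|\le\frac12-2^{j-k-2}$.
\item[(S3)] For the whole chain, the numbers $\lambda=\Lambda/K^k$ and $\mu=\Lambda\,\omega A_0v$ satisfy $|\lambda-1|\le\eta$ and $|\mu+1|\le\eta$.
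\end{enumerate}
\end{definition}

In dimension one, $p_0$ is the marked point, $\Lambda$ is the leverage and $\mu$ is the multiplier. The reader may wish to keep this case in mind. Note that $\|y_i\|\le\eps$, so a seed lies well inside $\Omega$.

\begin{named}{Doubling Lemma}
If there is a seed of level $k$, then there is a seed of level $k+1$, and $F$ has a sink of period $2^{k+1}$ in the interior of $\Omega$.
\end{named}

\begin{proof}[Proof of the Model Theorem]
By the Doubling Lemma it suffices to find a seed of level $1$. On the box $|x|\le\frac12$, $\|y\|\le1$ we have $F_1^2(x,y)=(-x,0)+O(\eps)$. Hence $\frac12(\mathrm{id}+F_1^2)$ maps this box into itself. By Brouwer's theorem it has a fixed point $p_0$, which is also fixed by $F_1^2$. Then $|x_0|\le\frac12$ and $|x_1-3|\le\frac1{10}$, so (S1) holds. Also $\Lambda=K+O(\eps)$ and $\mu=-1+O(\eps)$, which gives (S2) and (S3).
\end{proof}

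\subsection{Proof of the Main Theorem}\label{sec:main}

Write $r=1+\alpha$. Choose $K\ge100$ with $K^{1/\alpha-1}\ge200R$, and take $\delta_k=K^{-k/\alpha}$. This is a scale sequence. If $|x-x'|=t$, then
\begin{equation}\label{eq:holder}
|h_k'(x)-h_k'(x')|=O\bigl(K^{-k}\min(1,t/\delta_k)\bigr),\qquad\sum_k\delta_k^\alpha\min(1,t/\delta_k)\le C_\alpha t^\alpha.
\end{equation}
The second bound holds for any scale sequence, by summing two geometric series. Since $K^{-k}=\delta_k^\alpha$, we conclude that $\phi$ is $C^r$. For the same reason, every $g$ of $C^r$ norm at most $\eps$ is admissible.

For $N=1$, regard $\phi$ as a map of a large interval into its interior. The Model Theorem applies to every map in a $C^r$ neighborhood of it, as required.

For $N\ge2$, let $L(z_1,\dots,z_N)=(\pm z_N,z_1,\dots,z_{N-1})$, with the sign chosen so that $\det L>0$. Fix $b>0$ so small that $bL$ has $C^r$ norm at most $\eps/2$ on $\Omega$. Then
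\[
\phi(z_1)e_1+bLz=\Sigma(bLz),\qquad\text{where }\Sigma(w)=w+\phi(w_2/b)e_1.
\]
The linear map $bL$ is isotopic to the identity, so on $\Omega$ it agrees with a compactly supported smooth diffeomorphism of $\R^N$. Let $\vartheta$ be a smooth cutoff equal to $1$ on a large ball. For large $m$, the map
\[
w\mapsto w+m^{-1}\vartheta(w)\phi(w_2/b)e_1
\]
is a compactly supported $C^r$ diffeomorphism, and its $m$th iterate agrees with $\Sigma$ on $bL(\Omega)$. Composing the two, we get a compactly supported $C^r$ diffeomorphism $f$ of $\R^N$ that equals $\phi(z_1)e_1+bLz$ on $\Omega$.

Transfer $f$ to $M$ by a smooth chart, extending it by the identity. Every diffeomorphism sufficiently $C^r$-close to $f$ has the form $\phi(x)e_1+g$ on $\Omega$, with $g$ admissible. The Model Theorem completes the proof. \qed

\section{The Comb Lemma}\label{sec:comb}

In this section we build the comb. We first decide which cells carry which kinds of teeth.

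\paragraph{Coloring the cells.} We claim that, for some absolute constant $P$, there is a $P$-periodic coloring of $\Z$ with the six colors $\mathit{flat},-2,-1,0,1,2$ such that:
\begin{quote}
For every $s\in\Z$ and $j\in\{-2,\dots,2\}$, there is a flat $n$ for which both $s-n$ and $s-n-1$ have color $j$.
\end{quote}
Color $\Z/P\Z$ uniformly at random. Given $s$ and $j$, try $n=\lceil s/2\rceil+2t$ for $1\le t\le P/5$. For large $P$, all of the numbers $n$, $s-n$, $s-n-1$ that arise are distinct modulo $P$. So the trials are independent, and each succeeds with probability $6^{-3}$. The probability that some pair $(s\bmod P,j)$ fails is at most $5P(1-6^{-3})^{\lfloor P/5\rfloor}$. This is less than $1$ for large $P$, which proves the claim. Put $W=P+2$.

\paragraph{The teeth.} Divide each flat cell $[n,n+1]$ into $4K+2$ equal teeth. One is dead and has slope $1-\frac1{2K}$. The others are live and have slopes
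\[
1-\frac1K+\frac{i\eta}{K},\qquad i=-2K,\dots,2K.
\]
Divide each cell of color $j$ into steep teeth of length $\ell/K$, all of slope $1+K+jK\eta$. For small $\eta$ the resulting comb satisfies $|Z|\le1$.

\paragraph{Choosing the slopes.} Write $\mu=-1+a\eta$ and $\lambda=1+l\eta$, where $|a|,|l|\le1$. On the affine part of a steep tooth of color $j$, the slope of $G$ is
\[
s_2=K+\eta\bigl(a+(K+1)l+jK\bigr)+O(\eta^2).
\]
Therefore
\[
\lambda s_2/K=1+\eta l'+O(\eta^2),\qquad\text{where } l'=2l+(a+l)/K+j.
\]
Choose $j\in\{-2,\dots,2\}$ so that $|l'|\le\frac12$. On the live tooth with index $i$, the slope $s_1$ of $G$ satisfies $Ks_1=-1+\eta(Ka+(K-1)l+i)+O(\eta^2)$. Since $s_2/K=1+\eta(l'-l)+O(\eta^2)$, we obtain
\[
s_1s_2=-1+\eta\bigl(K(a+l)-l'+i\bigr)+O(\eta^2).
\]
Choose $|i|\le2K$ so that the expression in parentheses has absolute value at most $\frac12$. On the dead tooth we have instead $s_1s_2=-\frac12+O(\eta)$. For small $\eta$, these choices give the second assertion of the lemma.

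\paragraph{Finding the orbits.} Apply the coloring property with $s=\lfloor2c\rfloor$ and the chosen $j$. By periodicity we may take the flat cell $[n,n+1]$ within distance $P$ of $c$. In this cell, let $I_1$ be the live tooth with the chosen index, or else the dead tooth. Let $m_1$ be its center. The point $2c-m_1$ lies in $(s-n-1,s-n+1)$, and hence in a steep tooth $I_2$ of color $j$. Let $m_2$ be the center of $I_2$, and put $e=2c-m_1-m_2$. Then $|e|\le\ell/(2K)$, and both teeth lie in $[c-W,c+W]$.

Put $\beta=1$ in the live case and $\beta=\frac12$ in the dead case. On the affine parts of the two teeth,
\[
G(m_1+t_1)=m_2+e-\beta t_1/K,\qquad G(m_2+t_2)=m_1+e+Kt_2,
\]
up to errors $O(\eta)$ in the coefficients, uniformly in $c$. Without these errors, the equations for an orbit of period two are nonsingular and have the solution
\[
t_1=\frac{(K+1)e}{1+\beta},\qquad t_2=\frac{(1-\beta/K)e}{1+\beta}.
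\]
Here $|t_1|\le0.34\,\ell$ and $|t_2|\le0.34\,\ell/K$. The errors move the solution by $O(\eta)$. For small $\eta$ it stays within $0.35|I_i|$ of the centers, where the affine formulas are valid. This proves the lemma. \qed

\section{The Product Lemma}\label{sec:product}

A regular chain contains nearly degenerate matrices. We must show that its product is still stable under perturbations on the scale $K^{-k}$, and that it is very close to having rank one.

We begin with a recursion. Consider a chain of order $k+1$ with middle matrix $A=\left(\begin{smallmatrix}a&B\\C&D\end{smallmatrix}\right)$, and use subscripts $\pm$ for its two halves. Suppose $\Lambda_\pm\ne0$, and put
\begin{gather}
\kappa=\omega_+Av_-=a+B\tau_-+\sigma_+C+\sigma_+D\tau_-,\label{eq:kappa}\\
B'=B+\sigma_+D,\qquad C'=C+D\tau_-.\nonumber
\end{gather}
Equation~\eqref{eq:LDU} is the factorization
$Q=\left(\begin{smallmatrix}1&0\\\tau&I\end{smallmatrix}\right)\left(\begin{smallmatrix}\Lambda&0\\0&\Delta\end{smallmatrix}\right)\left(\begin{smallmatrix}1&\sigma\\0&I\end{smallmatrix}\right)$.
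Multiplying out $Q=Q_+AQ_-$ gives $\Lambda=\Lambda_+\kappa\Lambda_-$ and, if $\kappa\ne0$,
\begin{equation}\label{eq:rec}
\tau=\tau_++\frac{\Delta_+C'}{\Lambda_+\kappa},\qquad
\sigma=\sigma_-+\frac{B'\Delta_-}{\kappa\Lambda_-},\qquad
\Delta=\Delta_+\Bigl(D-\frac{C'B'}{\kappa}\Bigr)\Delta_-.
\end{equation}

\begin{named}{Product Lemma}
Let $\bA$ be a regular chain of order $k$, and let $n=2^k$.
\begin{enumerate}
\item[(a)] We have $\|\tau\|,\|\sigma\|\le\frac12$ and $\|\Delta\|=O(\eps K^{-3k})$. If $k\ge2$, then $\tau-\tau_+$ and $\sigma-\sigma_-$ are $O(\eps K^{-2k})$.
\item[(b)] Suppose $|\log(\Lambda/K^j)|\le\frac12$ for each subchain, where $j$ is its order. Let $\bar\bA$ be a chain with $\max_i\|\bar A_i-A_i\|\le\rho\le K^{-k}/10$. Then $\bar\bA$ is regular and $\|\bar\tau-\tau\|,\|\bar\sigma-\sigma\|\le\rho$. Also $|\log(\bar\Lambda/\Lambda)|\le K^j\rho$ for corresponding subchains of order $j$.
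\item[(c)] If $u_{i+1}=A_iu_i$ for $1\le i<n$, then
\[
\max_{1\le i<n}\|u_i\|\le\max\Bigl(\frac8K|(u_n)_x|,\ \|(u_1)_y\|\Bigr).
\]
\end{enumerate}
\end{named}

\begin{proof}
Let a dot denote the derivative in a direction with $\max_i\|\dot A_i\|\le1$. We show by induction that every regular chain of order $k$ satisfies
\begin{gather*}
\|\tau\|,\|\sigma\|\le\tfrac12(1-2^{-k}),\qquad\|\Delta\|\le2\eps K^{3-3k},\\
|\dot\Lambda/\Lambda|\le K^k,\qquad\|\dot\tau\|,\|\dot\sigma\|\le1-2^{-k},\qquad\|\dot\Delta\|\le2K^{3-3k}.
\end{gather*}
For $k=1$ we have $\Lambda=a>K/2$, $\tau=C/a$, $\sigma=B/a$ and $\Delta=D-CB/a$, so the bounds are immediate.

Now take a regular chain of order $k+1$. Regularity gives $\kappa>K^{1-k}/8$ and $\kappa\Lambda_\pm>K/4$. The induction hypothesis gives
\[
\|B'\|,\|C'\|\le2\eps,\qquad\|\dot B'\|,\|\dot C'\|\le2,\qquad|\dot\kappa|\le3.
\]
Thus $|\dot\kappa/\kappa|\le K^k$, and so $|\dot\Lambda/\Lambda|\le3K^k\le K^{k+1}$. By~\eqref{eq:rec}, the increments $\tau-\tau_+$ and $\sigma-\sigma_-$, together with their derivatives, are $O(\eps K^{-2k})$. Likewise $\Delta=O(\eps^2K^{-5k})$ and $\dot\Delta=O(\eps K^{-4k})$. For small $\eps$ this closes the induction and proves (a).

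For (b), follow the straight segment from $\bA$ to $\bar\bA$. As long as the chain stays regular, the derivative bounds show that each $\log\Lambda$ has changed by at most $K^j\rho\le\frac1{10}$. Since $\frac12+\frac1{10}<\log2$, regularity is never lost. Integrating the derivative bounds gives (b).

For (c), put $t=|(u_n)_x|=|\Lambda\omega u_1|$, $s=\|(u_1)_y\|$ and $m=\max(8t/K,s)$. If $k=1$, then $|(u_1)_x|\le2t/K+s/2\le m$. If $k\ge2$, let $h=n/2$. By regularity and (a),
\[
|(u_h)_x|=\bigl|\Lambda_-\omega u_1-\Lambda_-(\sigma-\sigma_-)(u_1)_y\bigr|\le4t/K+s/2\le m.
\]
Induction applied to $\bA_-$ gives $\|u_i\|\le m$ for $i<h$. Thinness then gives $\|(u_h)_y\|\le2\eps m$, so $\|u_h\|\le m$, and in turn $\|(u_{h+1})_y\|\le m$. Induction applied to $\bA_+$ bounds the remaining vectors.
\end{proof}

\section{The Doubling Lemma}\label{sec:doubling}

Fix a seed of level $k$, with the notation of its definition. Put $\delta=\delta_k$ and $c=x_0/\delta$. Let $G$ be the map~\eqref{eq:G} with this $c$ and with the seed's $\lambda$ and $\mu$. We first show that $G$ describes the return map of $F_{k+1}$. We then lift the two orbits supplied by the Comb Lemma.

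\subsection{The return map}

Define affine coordinates near $p_0$ by
\[
\Psi(\xi,Y)=p_0+\delta\bigl((\xi-c)v+K^{-k}(0,Y)\bigr),\qquad\mathcal D=\{|\xi-c|\le W,\ \|Y\|\le1\}.
\]
The $x$-coordinate of $\Psi(\xi,Y)$ is $\delta\xi$, and $\Psi(\mathcal D)$ is within $W\delta$ of $p_0$.

\begin{named}{Return Lemma}
For $z\in\Psi(\mathcal D)$ and $1\le i<n$, we have $\|F_{k+1}^i(z)-p_i\|\le R\delta/(4K)$. On $\mathcal D$, the map $\mathcal R=\Psi^{-1}F_{k+1}^n\Psi$ satisfies
\[
\mathcal R(\xi,Y)=(G(\xi),0)+O(\eps).
\]
\end{named}

\begin{proof}
Let $z=\Psi(\xi,Y)$ and $u=F_{k+1}(z)-p_1$. By (S1) and~\eqref{eq:adm},
\[
u=\bar A_0(z-p_0)+K^{-k}\delta Z(\xi)e_1,\qquad\bar A_0=A_0+O(\eps K^{-k}),
\]
where $\bar A_0$ is the average of $DF_k$ over the segment $[p_0,z]$. Thinness gives $u_y=O(\eps\delta)$ and $\omega A_0(0,Y)=O(\eps)$. Since $\Lambda=\lambda K^k$, it follows that
\[
\Lambda\omega u=\delta\bigl(\mu(\xi-c)+\lambda Z(\xi)+O(\eps)\bigr)=\delta\bigl(G(\xi)-c+O(\eps)\bigr).
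\]
Note that $|G(\xi)-c|\le(1+\eta)(W+1)\le2W$.

For $0\le\theta\le1$, let $u_i=F_k^{i-1}(p_1+\theta u)-p_i$, where $p_n=p_0$. Suppose that $\|u_i\|\le R\delta/K$ for all $1\le i<n$. By (S1) and~\eqref{eq:adm} again, $u_{i+1}=\bar A_iu_i$ for thin matrices $\bar A_i=A_i+O(\eps K^{-k})$. Part (b) of the Product Lemma shows that these form a regular chain, with $\bar\Lambda=\Lambda(1+O(\eps))$ and with $\bar\tau-\tau$ and $\bar\sigma-\sigma$ of size $O(\eps K^{-k})$. Hence
\begin{equation}\label{eq:final}
(u_n)_x=\theta\bar\Lambda\bar\omega u=\theta\delta\bigl(G(\xi)-c+O(\eps)\bigr).
\end{equation}
This is at most $3W\delta$ in absolute value. Part (c) now improves our supposition to
\[
\|u_i\|\le\max\bigl(24W\delta/K,\ O(\eps\delta)\bigr)\le R\delta/(4K).
\]
The supposition holds at $\theta=0$, so by continuity the improved bound holds up to $\theta=1$. The intermediate points therefore avoid $S_k\times\R^{N-1}$, and they form the orbit of $z$ under $F_{k+1}$.

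Write $\mathcal R(\xi,Y)=(\xi',Y')$. Equation~\eqref{eq:final} gives $\xi'=G(\xi)+O(\eps)$. By~\eqref{eq:LDU},
\[
Y'=K^k\bigl((\bar\tau-\tau)(\xi'-c)+\bar\Delta u_y/\delta\bigr)=O(\eps).\qedhere
\]
\end{proof}

\subsection{The doubled orbits}

Let $\{\xi_1,\xi_2\}$ be either orbit from the Comb Lemma, with teeth $I_1,I_2$ and slopes $s_1,s_2$. Put $\rho_0=\ell/(100K)$, and let
\[
\mathcal B_i=\{|\xi-\xi_i|\le\rho_0,\ \|Y\|\le1\}\subset\mathcal D.
\]
The map $G$ is affine on the $\xi$-range of each box, and $|s_1|\le\frac12$. By the Return Lemma, $\mathcal R(\mathcal B_1)\subset\mathcal B_2$, and on $\mathcal B_1$
\[
\mathcal R^2(\xi,Y)=\bigl(\xi_1+s_1s_2(\xi-\xi_1),\,0\bigr)+O(\eps).
\]
Since $|1+s_1s_2|\le1$, the map $\frac12(\mathrm{id}+\mathcal R^2)$ sends $\mathcal B_1$ into itself. Brouwer's theorem gives a fixed point of $\mathcal R^2$.

We obtain a periodic orbit $p_0',\dots,p_{2n-1}'$ of $F_{k+1}$, with $p'_i=(x'_i,y'_i)$. The numbers $x_0'/\delta$ and $x_n'/\delta$ are within $0.36|I_1|$ and $0.36|I_2|$ of the centers of $I_1$ and $I_2$. No other point of the orbit lies over $S_k$, so its least period is $2n$.

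\paragraph{Positions.} By~\eqref{eq:scales} we have $(R+1)\delta_{k+1}\le0.09\,\ell\delta$. So the interval of radius $(R+1)\delta_{k+1}$ about $x_0'$ lies in the affine part of $\delta I_1$. In the live case, the concentric interval of radius $R\delta_{k+1}$ is therefore contained in $S_{k+1}$. In the dead case it is disjoint from $S_{k+1}$.

Similarly, the interval of radius $R\delta_{k+1}/K$ about $x_n'$ lies in the affine part of the steep tooth $\delta I_2$, and so it misses $S_{k+1}$. For $1\le i<n$, the Return Lemma places the intervals of this radius about $x_i'$ and $x_{n+i}'$ inside the old interval about $x_i$. The function $\phi_{k+1}$ is affine on all of these intervals. Thus the live orbit satisfies (S1) at level $k+1$.

\paragraph{Derivatives.} Let $A_i'=DF_{k+1}(p_i')$, and use primes for the data of the chain $(A_1',\dots,A_{2n-1}')$. Each half of this chain is within $O(\eps K^{-k})$ of the old chain. By part (b) of the Product Lemma, each subchain of order $j\le k$ has
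\begin{equation}\label{eq:sub}
|\log(\Lambda/K^j)|\le\tfrac12-2^{j-k-2}+O(\eps K^{j-k})\le\tfrac12-2^{j-k-3}.
\end{equation}
The two halves have $\Lambda_\pm'=\Lambda(1+O(\eps))$, and their $\tau$ and $\sigma$ differ from the old ones by $O(\eps K^{-k})$. The two remaining matrices are
\[
A_0'=A_0+K^{-k}Z'(\xi_1)e_1e_1^T+O(\eps K^{-k}),\qquad
A_n'=A_0+K^{-k}Z'(\xi_2)e_1e_1^T+O(\eps K^{-k}).
\]
Using~\eqref{eq:kappa} for the middle matrix $A'_n$, we find
\[
\Lambda\kappa=\mu+\lambda Z'(\xi_2)+O(\eps)=s_2+O(\eps).
\]
Hence $\Lambda'=\Lambda(s_2+O(\eps))$, and
\begin{equation}\label{eq:newlambda}
\lambda'=\lambda s_2/K+O(\eps)\in[1-\eta,1+\eta].
\end{equation}
Together with~\eqref{eq:sub}, this is (S2) at level $k+1$. In particular the new chain is regular, so part (a) of the Product Lemma gives $\tau'=\tau+O(\eps K^{-k})$ and $\sigma'=\sigma+O(\eps K^{-k})$. The same calculation with $A_0'$ now yields $\Lambda\,\omega'A_0'v'=s_1+O(\eps)$. Therefore
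\begin{equation}\label{eq:newmu}
\mu'=s_1s_2+O(\eps).
\end{equation}
For the live orbit, \eqref{eq:newlambda} and~\eqref{eq:newmu} give (S3). This orbit is a seed of level $k+1$.

\subsection{The sink}

Every point of the dead orbit has a neighborhood that avoids $S_{k+1}\times\R^{N-1}$. All of $h_{k+1},h_{k+2},\dots$ are supported in $S_{k+1}$, so $F=F_{k+1}$ near the orbit. By~\eqref{eq:LDU} and the Product Lemma,
\[
DF^{2n}(p_0')=\Pi+E,\qquad\Pi=\Lambda'v'\omega'A_0',\qquad\|\Pi\|=O(K^k),\qquad\|E\|=O(\eps K^{-3k}).
\]
We have $\Pi^2=\mu'\Pi$, and $|\mu'|\le\frac34$ by~\eqref{eq:newmu}. For complex $\zeta$ with $|\zeta|\ge1$, it follows that
\[
(\zeta I-\Pi)^{-1}=\frac1\zeta\Bigl(I+\frac{\Pi}{\zeta-\mu'}\Bigr)
\]
has norm $O(K^k)$. Hence $\zeta I-\Pi-E$ is invertible. All eigenvalues of $DF^{2n}(p_0')$ thus lie in the open unit disc, and the orbit is a sink. This completes the proof of the Doubling Lemma. \qed

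\section{Prevalence and tangencies}\label{sec:further}

Theorem~\ref{thm:shy} uses our freedom to choose the scale sequence. Theorem~\ref{thm:tangency} uses the fact that $r<2$.

\begin{proof}[Proof of Theorem~\ref{thm:shy}]
Take $K$ and the diffeomorphism $f$ as in Section~\ref{sec:main}, but leave the scale sequence free. The support of $f$ and the norms of $Df$ and $Df^{-1}$ can be bounded independently of that sequence, because $\phi$ has $C^1$ norm $O(1)$. After a fixed rescaling we may regard $f$ as a diffeomorphism of $\T^N$.

If $g$ lies in a fixed small $C^1$ ball, then $f+g$ is a local diffeomorphism of degree one, and hence a diffeomorphism. On $\Omega$ it equals $\phi(x)e_1+bL+g$. It remains to choose the scales so that~\eqref{eq:adm} holds for all $g\in\mathcal K$ and $\phi$ has the required regularity.

For $X=C^r$ we did this in Section~\ref{sec:main}. For $X=C^1$, the derivatives of the maps in $\mathcal K$ are equicontinuous, so any sequence that decreases quickly enough will do.

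For $X=c^r$, let $\gamma(t)$ be the supremum of the H\"older quotients of $Dg$, over $g\in\mathcal K$ and distances at most $t$. Then $\gamma\le\eps$, and $\gamma(t)\to0$ as $t\to0$ by compactness. Choose a nondecreasing sequence $m_k\to\infty$ with
\[
m_0=1,\qquad m_{k+1}\le2m_k,\qquad m_k^\alpha\,\gamma(2^kK^{-k/\alpha})\le\eps.
\]
Then $\delta_k=m_kK^{-k/\alpha}$ satisfies both~\eqref{eq:scales} and~\eqref{eq:adm}. By~\eqref{eq:holder}, the derivative of $\sum_{k\ge k_0}h_k$ has H\"older seminorm at most a constant times $m_{k_0}^{-\alpha}$. So $\phi$, and with it $f$, is of class $c^r$.

Finally, let $\nu$ be any compactly supported probability measure on $X$, and let $g_*$ be a point of its support. The part of the support in a small closed ball about $g_*$ is a compact set $g_*+\mathcal K$ of positive measure. With $f$ as above, $(f-g_*)+g$ has infinitely many sinks for every $g\in g_*+\mathcal K$. So $\nu$ does not witness shyness.
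\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tangency}]
We use the quadratic rescaling theorem~\cite[Chapter~3, \S4]{PT93}, in the following form. After an arbitrarily small smooth perturbation of $f$, there are smooth diffeomorphisms $f_n\to f$, integers $m_n$, numbers $t_n\to0$, and uniformly $C^2$ charts on a neighborhood $V$ of a tangency point $q$, with these properties. For suitable $q_n\to q$, put $\Psi_n(u,w)=q_n+(t_nu,t_n^2w)$. Then $\Psi_n^{-1}f_n^{m_n}\Psi_n$ converges to $(u,w)\mapsto(w,w^2)$ in $C^2$ on compact sets. On each such set, the intermediate iterates avoid $V$ for large $n$.

Let $\phi$ and $b$ be as in Section~\ref{sec:main}. Let $\psi$ be a compactly supported $C^r$ function equal to $\phi(u)-u^2$ for $|u|\le10$, and put $S(u,w)=(u,w+\psi(u))$. Cut off $\Psi_nS\Psi_n^{-1}$ at a fixed distance from $q$. This gives a diffeomorphism $S_n$, supported in $V$, whose $C^r$ distance from the identity is at most a constant times $|t_n|^{2-r}$. Hence $S_nf_n\to f$ in $C^r$.

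Fix a large $n$, and let $\tilde f$ be sufficiently $C^r$-close to $S_nf_n$. On a fixed large compact set we can write
\[
\Psi_n^{-1}\tilde f^{\,m_n}\Psi_n=E\circ S\circ H,
\]
where $H=\Psi_n^{-1}f_n\tilde f^{\,m_n-1}\Psi_n$ and $E=\Psi_n^{-1}\tilde f(S_nf_n)^{-1}\Psi_n$. Here $H$ is $C^r$-close to $(w,w^2)$, because $S_nf_n$ is smooth along the first $m_n-1$ steps. The map $E$ is $C^r$-close to the identity.

Use the coordinates $x=H_1(u,w)$ and $y=bu$. They are $C^r$-close to $(w,bu)$, and they make the argument of $\psi$ exactly $x$. A $C^r$-small map composed on the right with a $C^r$-bounded map is $C^r$-small. So on $\Omega$ the return map is $(\phi(x),bx)$ plus a $C^r$-small error, and the Model Theorem gives infinitely many sinks.
\end{proof}

\section{Conclusion}

The main remaining question is what happens for $r\ge2$. Our construction stores about $K$ corrections side by side in order to gain a factor $K$ in slope, and this is why it stops at $\alpha=1$. On the interval the restriction is necessary at $r=2$, by Shen's theorem. In higher dimensions there is more room for corrections, but more derivatives must be corrected. We do not know whether open sets with infinitely many sinks exist for some $r>2$, or whether finiteness of sinks is prevalent in $C^\infty$.

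Density also remains open for diffeomorphisms of class $C^1$ and $c^r$. In those spaces a small perturbation can erase all but finitely many of our combs. An open set there would need a cascade that regenerates its fine structure through the dynamics itself.

\begin{thebibliography}{BMP18}

\bibitem[BCP22]{BCP22}
Pierre Berger, Sylvain Crovisier, and Enrique Pujals.
\newblock Germ-typicality of the coexistence of infinitely many sinks.
\newblock {\em Advances in Mathematics}, 406, 2022.

\bibitem[BD96]{BD96}
Christian Bonatti and Lorenzo D\'iaz.
\newblock Persistent nonhyperbolic transitive diffeomorphisms.
\newblock {\em Annals of Mathematics}, 143:357--396, 1996.

\bibitem[BD99]{BD99}
Christian Bonatti and Lorenzo D\'iaz.
\newblock Connexions h\'et\'eroclines et g\'en\'ericit\'e d'une infinit\'e de puits et de sources.
\newblock {\em Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, 32:135--150, 1999.

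\bibitem[Ber16]{Ber16}
Pierre Berger.
\newblock Generic family with robustly infinitely many sinks.
\newblock {\em Inventiones Mathematicae}, 205:121--172, 2016.

\bibitem[Ber17]{Ber17}
Pierre Berger.
\newblock Emergence and non-typicality of the finiteness of the attractors in many topologies.
\newblock {\em Proceedings of the Steklov Institute of Mathematics}, 297:1--27, 2017.

\bibitem[BF76]{BF76}
Rufus Bowen and John Franks.
\newblock The periodic points of maps of the disk and the interval.
\newblock {\em Topology}, 15:337--342, 1976.

\bibitem[BMP18]{BMP18}
Michael Benedicks, Marco Martens, and Liviana Palmisano.
\newblock Newhouse laminations.
\newblock Preprint, 2018.

\bibitem[Chr72]{Chr72}
Jens Peter Reus Christensen.
\newblock On sets of Haar measure zero in abelian Polish groups.
\newblock {\em Israel Journal of Mathematics}, 13:255--260, 1972.

\bibitem[CLM05]{CLM05}
Andr\'e de~Carvalho, Mikhail Lyubich, and Marco Martens.
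\newblock Renormalization in the H\'enon family, I: Universality but non-rigidity.
\newblock {\em Journal of Statistical Physics}, 121:611--669, 2005.

\bibitem[GK07]{GK07}
Anton Gorodetski and Vadim Kaloshin.
\newblock How often surface diffeomorphisms have infinitely many sinks and hyperbolicity of periodic points near a homoclinic tangency.
\newblock {\em Advances in Mathematics}, 208:710--797, 2007.

\bibitem[HSY92]{HSY92}
Brian Hunt, Tim Sauer, and James Yorke.
\newblock Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces.
\newblock {\em Bulletin of the American Mathematical Society}, 27:217--238, 1992.

\bibitem[Jak71]{Jak71}
Michael Jakobson.
\newblock On smooth mappings of the circle into itself.
\newblock {\em Mathematics of the USSR--Sbornik}, 14:161--185, 1971.

\bibitem[KH07]{KH07}
Vadim Kaloshin and Brian Hunt.
\newblock Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I.
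\newblock {\em Annals of Mathematics}, 165:89--170, 2007.

\bibitem[KSS07]{KSS07}
Oleg Kozlovski, Weixiao Shen, and Sebastian van Strien.
\newblock Density of hyperbolicity in dimension one.
\newblock {\em Annals of Mathematics}, 166:145--182, 2007.

\bibitem[MY01]{MY01}
Carlos Gustavo Moreira and Jean-Christophe Yoccoz.
\newblock Stable intersections of regular Cantor sets with large Hausdorff dimensions.
\newblock {\em Annals of Mathematics}, 154:45--96, 2001.

\bibitem[New74]{New74}
Sheldon Newhouse.
\newblock Diffeomorphisms with infinitely many sinks.
\newblock {\em Topology}, 13:9--18, 1974.

\bibitem[New79]{New79}
Sheldon Newhouse.
\newblock The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms.
\newblock {\em Publications Math\'ematiques de l'IH\'ES}, 50:101--151, 1979.

\bibitem[Pal00]{Pal00}
Jacob Palis.
\newblock A global view of dynamics and a conjecture on the denseness of finitude of attractors.
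\newblock {\em Ast\'erisque}, 261:335--347, 2000.

\bibitem[PT93]{PT93}
Jacob Palis and Floris Takens.
\newblock {\em Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}.
\newblock Cambridge University Press, 1993.

\bibitem[PV94]{PV94}
Jacob Palis and Marcelo Viana.
\newblock High dimension diffeomorphisms displaying infinitely many periodic attractors.
\newblock {\em Annals of Mathematics}, 140:207--250, 1994.

\bibitem[She04]{She04}
Weixiao Shen.
\newblock On the metric properties of multimodal interval maps and $C^2$ density of Axiom A.
\newblock {\em Inventiones Mathematicae}, 156:301--403, 2004.

\bibitem[TY86]{TY86}
Laura Tedeschini-Lalli and James Yorke.
\newblock How often do simple dynamical processes have infinitely many coexisting sinks?
\newblock {\em Communications in Mathematical Physics}, 106:635--657, 1986.

\end{thebibliography}

\end{document}
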